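# On minimal Möbius bands spanning a great circle - Uniqueness of the Lawson band.

Claude

*Autonomous unpublished manuscript*

**Abstract:** We prove that, up to isometry, Lawson's band is the only embedded minimal Möbius band in $\mathbb S^3$ bounded by a great circle. This confirms a conjecture of Bernstein–Ketover. Any such band yields a solution of the elliptic sinh-Gordon equation with integrable boundary conditions. We express the boundary condition, and the gluing along the core of the band, as symmetries of the Lax pair. These symmetries force the antiperiodic spectrum to be real and double, so that the solution has half the expected period. The band therefore contains the circle polar to its boundary, and the maximum principle then identifies it. We also deduce that every other immersed minimal Möbius band spanning a great circle has area at least $6\pi$.

**Classification AMS:** 53A10, 53C42, 37K10

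## 1 - Introduction.

**1.1 - The Lawson band.** We view $\mathbb S^3$ as the unit sphere of $\mathbb C^2$, with coordinates $(z,w)$, and we consider the polar great circles

$$C:=\{w=0\}\quad\text{and}\quad C^\perp:=\{z=0\}.$$

By a *minimal Möbius band spanning* $C$ we mean a minimal immersion $X:M\to\mathbb S^3$ of a compact Möbius band, smooth and immersive up to the boundary, which maps $\partial M$ diffeomorphically onto $C$. The basic example is the *Lawson band*

$$\Lambda:=\big\{(\cos(s)e^{i\theta},\sin(s)e^{2i\theta})\ \big|\ 0\le s\le\pi/2,\ \theta\in\mathbb R\big\}.\tag{1.1}$$

It is embedded, and it is one half of the minimal Klein bottle $\{\mathrm{Im}(w\bar z^2)=0\}$ found by Lawson in [15]. Our main result is Conjecture 3 of the paper [2] of Bernstein–Ketover.

**Theorem 1.1, Uniqueness**

*Every embedded minimal Möbius band spanning $C$ is the image of $\Lambda$ under an isometry of $\mathbb S^3$ preserving $C$.*

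**Remark 1.1.** No hypothesis is made on the symmetries, area or Morse index of the band. Embeddedness is needed, since replacing $e^{2i\theta}$ by $e^{2ki\theta}$ in (1.1) gives an immersed example for every $k\geq2$.

The main step applies also to immersed bands. The inward unit conormal of $X$ maps $\partial M$ to the circle $\{0\}\times\mathbb S^1$. We call the absolute value of its degree the *twisting number* of $X$. We will see that embedded bands have twisting number $2$.

**Theorem 1.2, Hidden symmetry**

*Let $X:M\to\mathbb S^3$ be a minimal Möbius band spanning $C$ with twisting number $2$. Then $X(M)$ is invariant under the half-turn $(z,w)\mapsto(-z,w)$, and $X$ maps a core circle of $M$ onto $C^\perp$.*

Theorem 1.1 has the following variational consequence. Note that $\Lambda$ has area approximately $15.22$, which is less than $6\pi$.

**Corollary 1.3, Least area**

*A minimal Möbius band spanning $C$ is either an embedding onto an isometric copy of $\Lambda$, or has area at least $6\pi$.*

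**Remark 1.2.** Conjecture 1 of [2] predicts that only the hemispheres have less area than $\Lambda$ among minimal surfaces spanning $C$. Corollary 1.3 verifies this for Möbius bands. We do not address other topological types.

**Remark 1.3.** It is shown in [2] that the least Willmore energy among Möbius bands in $\mathbb S^3$ bounded by $C$ is attained by an embedded minimal Möbius band. Theorem 1.1 identifies this minimizer as the Lawson band.

**1.2 - Minimal surfaces and integrable boundary conditions.** Minimal surfaces spanning $C$ are the links of minimal cones in $\mathbb R^4$ bounded by a plane, and thus model boundary singularities in the Plateau problem. By the work [9] of Hardt–Simon, the only embedded orientable examples are hemispheres. The non-orientable case is studied by Bernstein–Ketover in [1], [2] and [3]. Theorem 1.1 is the counterpart in this setting of Brendle's theorem [6] for the Clifford torus, and of the theorem [18] of Parise–Zhu for the critical catenoid. The closest earlier work is [3], where the techniques of Pinkall–Sterling [19] are applied to these bands to obtain partial rigidity results for $\Lambda$.

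Our approach comes from the paper [21] of Smith, which builds on [13] and [20]. There, a Durham boundary condition for the sinh-Gordon equation is replaced by a $K$-matrix identity relating the spectral parameters $\lambda$ and $1/\lambda$. The problem over a strip then reduces to a rationality condition, together with conditions at finitely many points of the spectral curve. Integrable boundary conditions have also been used by Hauswirth–Mira in [10] to classify Serrin bands.

We apply this idea to the strip lying between the boundary and the core of the Möbius band. The boundary carries the Neumann condition, which is the Durham condition with constant $K$-matrix (see also [4]). Along the core, the gluing acts as a second, antilinear, reflection of the Lax pair. The length and the twisting number of the boundary determine the holonomy at the two fixed points $\lambda=\pm1$. When the twisting number is $2$, these data locate the whole antiperiodic spectrum, and we obtain a rationality property which was not imposed: half of the period is again a period.

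The theorems of [21] concern spectral curves of even genus without real branch points, which already excludes $\Lambda$ (see Remark 3.1). We therefore work directly with the holonomy, in the manner of Hitchin [11], and we will not need to know that our solutions are of finite type. Two other ideas are borrowed. Theorem 3.5 is modelled on Borg's theorem [5] that a Hill potential whose antiperiodic eigenvalues are all double has half the period. Lemma 4.2 adapts the rotation argument of [9], with Lawson bands in place of hemispheres.

**1.3 - Structure of paper.** Section 2 derives the boundary value problem and the symmetries of its Lax pair. Section 3 contains the main argument, in which we count the antiperiodic spectrum and halve the period. In Section 4, we apply the maximum principle and prove the three results stated above. Appendix A provides the area estimate used for Corollary 1.3.

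## 2 - The Möbius band and its Lax pair.

**2.1 - Conformal coordinates.** Let $X:M\to\mathbb S^3$ be a minimal Möbius band spanning $C$, with twisting number $n$. We also write $X$ for its lift to the orientation cover of $M$. The following reduction is standard (compare [3]).

**Lemma 2.1**

*For some $P,L>0$, the orientation cover of $M$ identifies with $\Omega:=(\mathbb R/2P\mathbb Z)\times[0,2L]$ in such a way that its deck transformation is*

$$\gamma(x,y):=(x+P,2L-y),$$

*and the fundamental forms of $X$, with respect to a suitable unit normal $N$, are $e^{2u}(dx^2+dy^2)$ and $2\,dx\,dy$. The function $u$ satisfies*

$$u_{xx}+u_{yy}+2\sinh(2u)=0,\qquad u_y(x,0)=0,\qquad u\circ\gamma=u,\tag{2.1}$$

*and*

$$\int_0^{2P}e^{u(x,0)}dx=2\pi,\qquad\int_0^{2P}e^{-u(x,0)}dx=2\pi n.\tag{2.2}$$

**Proof:** The cover is a compact annulus, and is thus conformally diffeomorphic to some $\Omega$. The anticonformal diffeomorphisms of $\Omega$ are the maps $(x,y)\mapsto(c-x,y)$ and $(x,y)\mapsto(x+c,2L-y)$. Among these, $\gamma$ is the only involution without fixed points.

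Since $X$ is minimal, $\mathrm{II}(\partial_x,\partial_x)-i\,\mathrm{II}(\partial_x,\partial_y)$ is holomorphic. Its real part vanishes along $\partial\Omega$, because $C$ is a geodesic, and so it is an imaginary constant. This constant is non-zero, for otherwise $M$ would be immersed in a great $2$-sphere, and would be orientable. Rescaling the coordinates and choosing the sign of $N$ now gives $\mathrm{II}=2\,dx\,dy$.

With $e_1:=e^{-u}X_x$ and $e_2:=e^{-u}X_y$, the structure equations are

$$\begin{aligned}
X_x&=e^ue_1,&X_y&=e^ue_2,\\
(e_1)_x&=-u_ye_2-e^uX,&(e_1)_y&=u_xe_2+e^{-u}N,\\
(e_2)_x&=u_ye_1+e^{-u}N,&(e_2)_y&=-u_xe_1-e^uX,\\
N_x&=-e^{-u}e_2,&N_y&=-e^{-u}e_1.
\end{aligned}\tag{2.3}$$

The first relation of (2.1) is the Gauss equation. The second holds because $C$ is a geodesic, and the third because $X\circ\gamma=X$.

The circle $\{y=0\}$ projects diffeomorphically onto $\partial M$. Along it, by (2.3), the pair $(X,e_1)$ rotates in $\mathbb C\times\{0\}$ with angular speed $e^u$, and the pair $(e_2,N)$ rotates in $\{0\}\times\mathbb C$ with angular speed $e^{-u}$. This proves (2.2). $\square$

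We call the image in $M$ of the circle $\{y=L\}$ the *core*. It is covered twice by this circle.

**Lemma 2.2**

*If $X$ is an embedding, then $n=2$.*

**Proof:** Let $j$ denote the linking number of $C$ with the image of the core. The circles $\{y=c\}$, for $0\le c<L$, give an isotopy, avoiding the core, from $C$ to the boundary of a thin Möbius band about the core. It follows that $j$ is odd, and that $C$ is isotopic to the $(2,j)$-cable of a knot. By Seifert's formula for satellites (Theorem 6.15 of [17]), the Alexander polynomial of this cable is a multiple of that of the $(2,j)$ torus knot, namely $(s^{|j|}+1)/(s+1)$. Since $C$ is unknotted, $|j|=1$.

Write $X=(z,w)$. Up to sign, $j$ is the winding number of $w$ along the core. As $w$ does not vanish for $0<y\le L$, it winds $\pm2$ times along every circle $\{y=c\}$ with $0<c\le L$. Finally, as $y\to0$, $(0,w/y)$ converges uniformly to $e^ue_2$, so that $n=2$. $\square$

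**2.2 - The Lax pair.** For $t\in\mathbb C$, we define

$$U(t):=\begin{pmatrix}-\frac i2u_y&\cosh(t-u)\\-\cosh(t+u)&\frac i2u_y\end{pmatrix},\qquad V(t):=i\begin{pmatrix}\frac12u_x&\sinh(t-u)\\-\sinh(t+u)&-\frac12u_x\end{pmatrix}.$$

The usual spectral parameter is $\lambda=e^{2t}$. We also denote

$$K:=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad S:=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.$$

A direct computation gives

$$U_y-V_x+[U,V]=-\frac i2\big(u_{xx}+u_{yy}+2\sinh(2u)\big)S=0.$$

The system $\Psi_x=U\Psi$, $\Psi_y=V\Psi$ is therefore integrable for every $t$. In particular, its holonomies around the circles $\{y=c\}$ are conjugate to one another in $\mathrm{SL}(2,\mathbb C)$.

**Lemma 2.3**

*The matrix $U(t)$ lies in $\mathfrak{su}(2)$ when $t$ is imaginary. Furthermore, for all $t$,*

$$U(x,y;t+i\pi)=S\,U(x,y;t)\,S,\tag{2.4}$$

$$K\,U(x,0;t)=U(x,0;-t)\,K,\tag{2.5}$$

$$U(x+P,L;t)=\overline{U(x,L;\bar t)}.\tag{2.6}$$

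**Remark 2.1.** Up to a change of gauge, (2.5) is the Sklyanin condition of [21] in the Neumann case. The relation (2.6) takes its place along the core.

**Proof:** The first assertion and (2.4) hold by inspection, and so does (2.5), given that $u_y(x,0)=0$. Since $u\circ\gamma=u$, we have $u(x+P,L)=u(x,L)$ and $u_y(x+P,L)=-u_y(x,L)$, which gives (2.6). $\square$

Let $\Phi(x',x;t)$ denote the transport along $\{y=0\}$ from $x$ to $x'$, so that

$$\partial_{x'}\Phi(x',x;t)=U(x',0;t)\Phi(x',x;t),\qquad\Phi(x,x;t)=\mathrm{Id}.$$

It is entire in $t$ and, by (2.4) and (2.5),

$$\Phi(x',x;t+i\pi)=S\Phi(x',x;t)S,\qquad\Phi(x',x;-t)=K\Phi(x',x;t)K^{-1}.\tag{2.7}$$

We define the *holonomy* and the *antiperiodic discriminant* by

$$H(x;t):=\Phi(x+2P,x;t),\qquad D(t):=2+\mathrm{Tr}(H(x;t)).$$

The function $D$ does not depend on $x$, and it vanishes precisely when $-1$ is an eigenvalue of $H$. By (2.7), it is even and $i\pi$-periodic. There is thus an entire function $d$ such that

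$$D(t)=d(\cosh(2t)).\tag{2.8}$$

We now determine the effect of the gluing along the core. The linear algebra used here is classical (see Section 4.6 of [12]).

**Lemma 2.4**

*The function $d$ is real and non-negative over $\mathbb R$. If $\cosh(2t)$ is a real zero of $d$, then $H(x;t)=-\mathrm{Id}$ for all $x$.*

**Proof:** Suppose that $\cosh(2t)$ is real. By (2.7), we may assume that $t$ lies in $i\mathbb R$, in $\mathbb R$, or in $\mathbb R+i\pi/2$. If $t\in i\mathbb R$, then $H\in\mathrm{SU}(2)$, and both assertions are clear.

In the other two cases, let $T(t)$ denote the transport along $\{y=L\}$ from $0$ to $P$. By (2.6), the transport from $P$ to $2P$ is $\overline{T(\bar t)}$. This equals $\overline{T(t)}$ when $t\in\mathbb R$. When $t\in\mathbb R+i\pi/2$, we have $\bar t=t-i\pi$, and it equals $S\overline{T(t)}S$ by (2.4). Set $B:=T(t)$ in the former case, and $B:=ST(t)$ in the latter. In both cases, $H$ is conjugate to $\overline BB$, and $|\mathrm{Det}(B)|=1$. Hence

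$$\mathrm{Tr}(H)=|B_{11}|^2+|B_{22}|^2+2\mathrm{Re}(B_{12}\overline{B_{21}})\ge2|B_{11}B_{22}|-2|B_{12}B_{21}|\ge-2,$$

which is the first assertion.

Suppose now that $-1$ is an eigenvalue of $\overline BB$. The antilinear map $v\mapsto\overline{Bv}$ has square $\overline BB$. It therefore preserves the corresponding eigenspace, over which its square is $-\mathrm{Id}$. However, the square of an antilinear map of a complex line is a non-negative multiple of the identity. The eigenspace is thus the whole of $\mathbb C^2$, and $H=-\mathrm{Id}$. $\square$

## 3 - The antiperiodic spectrum.

**3.1 - Asymptotics.** We require an estimate for $\Phi$ at large values of the spectral parameter. Such estimates are well known (see [14]), and we give a short proof of the version that we use. Denote

$$\kappa:=\cosh(t),\qquad G(x):=\begin{pmatrix}e^{-u(x,0)/2}&0\\0&e^{u(x,0)/2}\end{pmatrix}.$$

**Lemma 3.1**

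*As $\mathrm{Re}(t)\to+\infty$, uniformly in $\mathrm{Im}(t)$, $x$ and $\xi\in[-2P,2P]$,*

$$G(x+\xi)^{-1}\Phi(x+\xi,x;t)G(x)=\mathrm{Exp}(\xi\kappa K)+\mathrm O\big(|\kappa|^{-1}e^{|\xi||\mathrm{Im}(\kappa)|}\big).\tag{3.1}$$

**Proof:** We have $e^{\pm u}\cosh(t\mp u)=\kappa+\mathrm O(|\kappa|^{-1})$. Along $\{y=0\}$, the substitution $\Psi=G\Psi_1$ therefore transforms $\Psi_x=U\Psi$ into

$$\Psi_1'=\Big(\kappa K+\frac12u_xS+\mathrm O(|\kappa|^{-1})\Big)\Psi_1.$$

Since $[K,KS]=-2S$, the further substitution $\Psi_1=\big(\mathrm{Id}+\frac{u_x}{4\kappa}KS\big)\Psi_2$ gives

$$\Psi_2'=\big(\kappa K+\mathrm O(|\kappa|^{-1})\big)\Psi_2.$$

The matrix $\mathrm{Exp}(\xi\kappa K)$ has operator norm $e^{|\xi||\mathrm{Im}(\kappa)|}$. By Duhamel's formula and Gronwall's inequality, the transport of the last system has the form of the right-hand side of (3.1). Undoing the second substitution introduces only an error of the same order. $\square$

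For large integers $m$, consider the contour

$$\Gamma_m:=\{t\in\mathbb C\ |\ P|\cosh(t)|=m\pi\}.$$

The circles $\{|\zeta|=m\pi\}$ remain at distance $\pi/2$ from the zeroes of the cosine, so that $e^{|\mathrm{Im}(\zeta)|}/|\cos(\zeta)|$ is uniformly bounded over them. Taking the trace of (3.1) with $\xi=2P$, and using that $D$ is even, we obtain

$$D(t)=4\cos^2(P\kappa)\big(1+\mathrm O(1/m)\big)\quad\text{over }\Gamma_m.\tag{3.2}$$

**3.2 - Counting zeroes.** For the rest of Section 3, we suppose that $n=2$. By (2.2),

$$\int_0^{2P}\cosh(u(x,0))dx=3\pi,\qquad\int_0^{2P}\sinh(u(x,0))dx=-\pi.\tag{3.3}$$

At the fixed points $\lambda=\pm1$, the system along $\{y=0\}$ integrates explicitly, because

$$U(x,0;0)=\cosh(u)K,\qquad U(x,0;i\pi/2)=-i\sinh(u)\begin{pmatrix}0&1\\1&0\end{pmatrix}.\tag{3.4}$$

By (3.3), the holonomy equals $-\mathrm{Id}$ at both of these points, and so

$$d(1)=d(-1)=0.\tag{3.5}$$

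We find further zeroes by an oscillation argument. Let $t_m$ denote the positive real point of $\Gamma_m$.

**Lemma 3.2**

*For all large $m$, the function $D$ has at least $m-2$ distinct zeroes in $]0,t_m[$.*

**Proof:** For real $t$, the matrix $U(x,0;t)$ is real. Given a unit vector $v\in\mathbb R^2$, let $\alpha(v,t)$ denote the net clockwise angle through which $\Phi(x,0;t)v$ turns as $x$ runs from $0$ to $2P$. The function

$$a(t):=\max_{|v|=1}\alpha(v,t)$$

is continuous. Since $\mathrm{Exp}(\theta K)$ is the clockwise rotation through $\theta$, (3.3) and (3.4) give $a(0)=3\pi$.

Now take $t=t_m$ and $v=(1,0)$. By (3.1), the vector $G(x)^{-1}\Phi(x,0;t_m)v$ turns through $2m\pi+\mathrm O(1/m)$. The positive diagonal matrix $G(x)$ changes the direction of every vector by less than $\pi/2$, and $G(0)$ preserves the direction of $v$. Thus, for large $m$,

$$a(t_m)\ge2m\pi-\pi/2-\mathrm O(1/m)>(2m-1)\pi.$$

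It follows that $a$ takes each of the $m-2$ values $5\pi,7\pi,\dots,(2m-1)\pi$ in $]0,t_m[$. At any such point, $H(0;t)$ sends some vector to a negative multiple of itself. As $H$ has unit determinant, $\mathrm{Tr}(H)\le-2$, and so $D(t)=0$ by Lemma 2.4. $\square$

**Lemma 3.3**

*Every zero of $d$ is real and of order exactly $2$.*

**Proof:** Write $E:=\cosh(2t)$, so that $E+1=2\kappa^2$. The image of $\Gamma_m$ in the $E$-plane is the boundary of the disk

$$\mathbb D_m:=\{|E+1|<2(m\pi/P)^2\}.$$

The function $4\cos^2(P\kappa)$ is entire in $E$. Its zeroes in $\mathbb D_m$ are the $m$ points where $P\kappa=\pm(j-1/2)\pi$, for $1\le j\le m$, and each is double. By (3.2) and Rouché's theorem, for large $m$, the function $d$ has exactly $2m$ zeroes in $\mathbb D_m$, counted with multiplicity.

By (3.5) and Lemma 3.2, $d$ has at least $m$ distinct real zeroes in $\mathbb D_m$, namely $-1$, $1$, and $m-2$ points greater than $1$. Each has order at least $2$, because $d$ is non-negative over $\mathbb R$. They therefore all have order exactly $2$, and $\mathbb D_m$ contains no others. Since these disks exhaust $\mathbb C$, the lemma is proven. $\square$

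**Remark 3.1.** For the Lawson band, $u(x,0)$ is constant, and $d(E)=2+2\cos(\pi\sqrt{4E+5})$, which has double zeroes at $-1,1,5,11,\dots$. The point $E=-5/4$ gives real branch points of the spectral curve at $\lambda=-2$ and $\lambda=-1/2$.

**3.3 - Halving the period.** We first restate Lemma 3.3 as a divisibility property.

**Lemma 3.4**

*Every zero $t_0$ of $D$ has even order $2k$, say, and for all $x$ the matrix $H(x;t)+\mathrm{Id}$ vanishes to order at least $k$ at $t_0$.*

**Proof:** If $\cosh(2t_0)\ne\pm1$, then $\sinh(2t_0)\neq0$, so that $k=1$ by Lemma 3.3, and the assertion follows from Lemma 2.4.

Otherwise, $t_0$ is imaginary and $k=2$. For imaginary $t$, we have $H\in\mathrm{SU}(2)$, and so

$$\mathrm{Tr}\big((H+\mathrm{Id})(H+\mathrm{Id})^*\big)=2D(t)=\mathrm O(|t-t_0|^4).$$

Every entry of $H+\mathrm{Id}$ is thus $\mathrm O(|t-t_0|^2)$ along the imaginary axis. Being holomorphic, it vanishes to order at least $2$ at $t_0$. $\square$

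**Theorem 3.5**

*If $n=2$, then $u(x+P,y)=u(x,y)$ over the whole of $\Omega$.*

**Proof:** Fix $x$, denote $\delta:=u(x+P,0)-u(x,0)$, and define

$$Z(t):=\Phi(x+P,x;t)+\Phi(x-P,x;t).$$

Since $U$ is $2P$-periodic,

$$Z(t)=\Phi(x-P,x;t)\big(H(x;t)+\mathrm{Id}\big).$$

By Lemma 3.4, the function

$$h(t):=Z_{11}(t)^2/D(t)$$

is entire. By (2.7), it is $i\pi$-periodic, and

$$h(-t)=Z_{22}(t)^2/D(t).\tag{3.6}$$

We now apply (3.1) with $\xi=\pm P$. We have $G(x+P)=G(x-P)$ and

$$\mathrm{Exp}(P\kappa K)+\mathrm{Exp}(-P\kappa K)=2\cos(P\kappa)\mathrm{Id}.$$

Thus, over $\Gamma_m\cap\{\mathrm{Re}(t)>0\}$,

$$Z(t)=2\cos(P\kappa)\left[\begin{pmatrix}e^{-\delta/2}&0\\0&e^{\delta/2}\end{pmatrix}+\mathrm O(1/m)\right].$$

By (3.2) and (3.6), over the same set,

$$h(t)=e^{-\delta}+\mathrm O(1/m),\qquad h(-t)=e^{\delta}+\mathrm O(1/m).\tag{3.7}$$

The contours $\Gamma_m$ bound compact sets which exhaust the cylinder $\mathbb C/i\pi\mathbb Z$. By the maximum modulus principle, $h$ is bounded, and by Liouville's theorem, it is constant. Comparing the two limits in (3.7) gives $\delta=0$.

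The solutions $u(x,y)$ and $u(x+P,y)$ therefore have the same Cauchy data along $\{y=0\}$. Since $u_y$ vanishes along this line, their even extensions across it are $C^2$ solutions of the sinh-Gordon equation, and are thus real analytic for $|y|<2L$. The equation determines their Taylor series along $\{y=0\}$ from the Cauchy data, and so the two solutions coincide. $\square$

## 4 - Uniqueness.

**4.1 - Annuli spanning polar circles.** We use the maximum principle for minimal surfaces in the following form. In this section and in Appendix A, $\Delta$ and $\nabla$ refer to the induced metric.

**Lemma 4.1**

*Let $X$ be a minimal immersion into $\mathbb S^3$ of a surface with smooth boundary, and let $p$ be an interior or boundary point. Let $F$ be a smooth function near $X(p)$, with non-vanishing gradient, whose zero set is a minimal surface. If $f:=F\circ X$ is non-positive near $p$, and if $f$ and $df$ both vanish at $p$, then $f$ vanishes near $p$.*

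**Proof:** Let $\mu$ denote the normalized gradient of $F$. Since $X$ is minimal,

$$\Delta f=\big[\Delta_{\mathbb S^3}F-\mathrm{Hess}(F)(\mu,\mu)\big]+\big[\mathrm{Hess}(F)(\mu,\mu)-\mathrm{Hess}(F)(N,N)\big].$$

The first bracket vanishes over the minimal surface $\{F=0\}$, and is thus $\mathrm O(|f|)$. The second is bounded by a multiple of $\sqrt{1-\langle\mu,N\rangle^2}$, and is thus $\mathrm O(|\nabla f|)$. Near $p$, we therefore have

$$\Delta f+\langle b,\nabla f\rangle-cf\ge0,$$

for some bounded vector field $b$ and some constant $c\geq0$. The conclusion follows from the strong maximum principle and Hopf's boundary point lemma (Theorem 3.5 and Lemma 3.4 of [8]). $\square$

**Lemma 4.2**

*Let $X=(z,w)$ be a minimal immersion of $A:=(\mathbb R/2P\mathbb Z)\times[0,L]$ into $\mathbb S^3$ which maps $\{y=0\}$ into $C$ and $\{y=L\}$ into $C^\perp$. Suppose that, over the interior of $A$, the functions $z$ and $w$ do not vanish, and have winding numbers $1$ and $2$ respectively. Then, for some $c\in\mathbb R$, the function $e^{-ic}w\bar z^2$ is real and non-negative over $A$.*

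**Proof:** Since $X$ is an immersion, $w_y\ne0$ along $\{y=0\}$, and $z_y\ne0$ along $\{y=L\}$. Hence

$$w=y\,w_0,\qquad z=(L-y)z_0,$$

where $w_0$ and $z_0$ are smooth and nowhere zero over $A$. The function $w_0\bar z_0^2$ has zero winding number, and so has a smooth argument $\chi:A\to\mathbb R$. Let $c$ denote the maximum of $\chi$, and let $p$ be any point where it is attained. Since $A$ is connected, it is enough to show that $\chi=c$ near $p$.

If $p\notin\{y=L\}$, we set $F:=\mathrm{Im}(e^{-ic}w\bar z^2)$, so that

$$F\circ X=y\,|w_0|\,|z|^2\sin(\chi-c).$$

If $p\in\{y=L\}$, we set $F:=\mathrm{Im}\big((e^{-ic}w)^{1/2}\bar z\big)$, using the branch of the square root for which $(e^{-ic}w)^{1/2}\bar z_0$ is positive at $p$. Then, near $p$,

$$F\circ X=(L-y)\,|z_0|\,|w|^{1/2}\sin\big((\chi-c)/2\big).$$

In each case, the gradient of $F$ over $\mathbb S^3$ is non-zero at $X(p)$. For interior $p$, we see this by differentiating along the rotation $w\mapsto e^{i\theta}w$. For boundary $p$, we differentiate in the directions normal to $C$ or to $C^\perp$. The zero set of $F$ near $X(p)$ is thus a smooth surface. It is contained in the rotated Lawson Klein bottle $\{\mathrm{Im}(e^{-ic}w\bar z^2)=0\}$, and is therefore minimal.

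The function $F\circ X$ is non-positive near $p$ and vanishes at $p$. Its derivative also vanishes there: an interior $p$ is a local maximum, and at a boundary $p$ two of the smooth factors above vanish. By Lemma 4.1, $F\circ X$ vanishes near $p$, and hence $\chi=c$ near $p$. $\square$

**4.2 - Proofs of main results.** We use the coordinates of Lemma 2.1 throughout.

**Proof of Theorem 1.2:** By Theorem 3.5, the coefficients of (2.3) are $P$-periodic in $x$. There is therefore a constant orthogonal transformation $R$ of $\mathbb R^4$ which, for all $(x,y)$, sends the frame $(X,e_1,e_2,N)$ at $(x,y)$ to the frame at $(x+P,y)$. By periodicity and (2.2),

$$\int_0^Pe^{u(x,0)}dx=\pi,\qquad\int_0^Pe^{-u(x,0)}dx=2\pi.$$

Between $(0,0)$ and $(P,0)$, the pair $(X,e_1)$ thus turns through $\pi$, and the pair $(e_2,N)$ turns through $2\pi$. Hence $R(z,w)=(-z,w)$, which proves the first assertion.

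Since $X\circ\gamma=X$,

$$X(x,L)=X(x+P,L)=RX(x,L).$$

The core is therefore mapped into the fixed circle $C^\perp$ of $R$. It is mapped onto this circle, because every immersion of one circle into another is surjective. $\square$

**Proof of Theorem 1.1:** By Lemma 2.2, $n=2$, so that, as we have just seen, $X$ maps the core onto $C^\perp$. It also maps $\partial M$ onto $C$. Since $X$ is injective, no other point of $M$ is mapped to either circle. Writing $X=(z,w)$, we conclude that neither $z$ nor $w$ vanishes for $0<y<L$.

By their behaviour near $\{y=0\}$, the winding numbers of $z$ and $w$ are $\pm1$ and $\pm2$. Conjugating one or both coordinates of $\mathbb C^2$, we may take both signs to be positive. By Lemma 4.2, after a rotation of the second coordinate, $w\bar z^2$ is real and non-negative for $0\le y\le L$. This region projects onto $M$, and so

$$X(M)\subseteq\{(z,w)\in\mathbb S^3\ |\ w\bar z^2\in[0,\infty[\,\}=\Lambda.$$

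The set $X(M)\setminus C$ is closed in the connected surface $\Lambda\setminus C$ by compactness, and open by invariance of domain. Hence $X(M)=\Lambda$. All the isometries that we have used preserve $C$. $\square$

**Proof of Corollary 1.3:** Apply Theorem 1.1 if $X$ is an embedding, and Lemma A.1 if it is not. $\square$

## A - Area and embeddedness.

The following estimate is a boundary version of the Li–Yau inequality [16], in the spirit of the extended monotonicity formula of Ekholm–White–Wienholtz [7]. We claim no novelty for it.

**Lemma A.1**

*A minimal Möbius band spanning $C$ which is not embedded has area at least $6\pi$.*

**Proof:** Let $q=(q_1,q_2)\in\mathbb S^3$ have $a$ interior preimages and $b$ boundary preimages, where $a+b\ge2$. The function $f:=1-\langle X,q\rangle$ satisfies $\Delta f=2(1-f)$ and $|\nabla f|^2\le2f-f^2$. Away from the preimages of $q$, we therefore have

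$$\Delta\,\mathrm{Ln}(f)\ge-1.$$

Near each preimage, $f=r^2/2+\mathrm O(r^3)$, where $r$ denotes intrinsic distance to that point. The flux of $\nabla\,\mathrm{Ln}(f)$ across $\{r=\varepsilon\}$ thus tends to $4\pi$ at an interior preimage, and to $2\pi$ at a boundary preimage. With $\nu$ denoting the outward unit conormal, the divergence theorem gives

$$\mathrm{Area}(X)\ge4\pi a+2\pi b+\int_{\partial M}\frac{\langle\nu,q\rangle}{1-\langle X,q\rangle}\,dl.$$

Recall that $\nu$ takes values in $\{0\}\times\mathbb S^1$. If $q\in C$, then the integrand vanishes, $b=1$, and $a\ge1$. If $q\notin C$, then $a\ge2$, and the integral is bounded in absolute value by

$$\int_0^{2\pi}\frac{|q_2|}{1-|q_1|\cos(\theta)}\,d\theta=2\pi.$$

In either case, the area is at least $6\pi$. $\square$

For comparison, by (1.1) and the Cauchy–Schwarz inequality,

$$\mathrm{Area}(\Lambda)=2\pi\int_0^{\pi/2}\sqrt{1+3\sin^2(s)}\,ds\le\pi^2\sqrt{5/2}<6\pi.$$

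## B - Bibliography.

[1] Bernstein J., Ketover D., Minimal equatorial fillings, arXiv:2609.26701

[2] Bernstein J., Ketover D., On the Willmore energy of Möbius bands, arXiv:2609.26745

[3] Bernstein J., Ketover D., Minimal equatorial fillings of low index, arXiv:2610.00247

[4] Bobenko A., Kuksin S. B., Small-amplitude solutions of the sine-Gordon equation on an interval under Dirichlet or Neumann boundary conditions, *J. Nonlinear Sci.*, **5**, (1995), 207–232

[5] Borg G., Eine Umkehrung der Sturm-Liouvilleschen Eigenwertaufgabe, *Acta Math.*, **78**, (1946), 1–96

[6] Brendle S., Embedded minimal tori in $\mathbb S^3$ and the Lawson conjecture, *Acta Math.*, **211**, (2013), 177–190

[7] Ekholm T., White B., Wienholtz D., Embeddedness of minimal surfaces with total boundary curvature at most $4\pi$, *Ann. of Math.*, **155**, (2002), 209–234

[8] Gilbarg D., Trudinger N. S., *Elliptic Partial Differential Equations of Second Order*, Classics in Mathematics, Springer-Verlag, (2001)

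[9] Hardt R., Simon L., Boundary regularity and embedded solutions for the oriented Plateau problem, *Ann. of Math.*, **110**, (1979), 439–486

[10] Hauswirth L., Mira P., All Serrin bands are unduloidal, arXiv:2610.20581

[11] Hitchin N. J., Harmonic maps from a 2-torus to the 3-sphere, *J. Diff. Geom.*, **31**, (1990), 627–710

[12] Horn R. A., Johnson C. R., *Matrix Analysis*, second edition, Cambridge University Press, (2013)

[13] Kilian M., Smith G., On the elliptic sinh-Gordon equation with integrable boundary conditions, *Nonlinearity*, **34**, (2021), 5119–5135

[14] Klein S., *A spectral theory for simply periodic solutions of the sinh-Gordon equation*, Lecture Notes in Mathematics, **2229**, Springer, (2018)

[15] Lawson H. B., Complete minimal surfaces in $\mathbb S^3$, *Ann. of Math.*, **92**, (1970), 335–374

[16] Li P., Yau S.-T., A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces, *Invent. Math.*, **69**, (1982), 269–291

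[17] Lickorish W. B. R., *An Introduction to Knot Theory*, Graduate Texts in Mathematics, **175**, Springer-Verlag, (1997)

[18] Parise D., Zhu J. J., Uniqueness of free boundary minimal annuli, arXiv:2609.17512

[19] Pinkall U., Sterling I., On the classification of constant mean curvature tori, *Ann. of Math.*, **130**, (1989), 407–451

[20] Sklyanin E. K., Boundary conditions for integrable equations, *Funct. Anal. Appl.*, **21**, (1987), 164–166

[21] Smith G. A., On the elliptic sinh-Gordon equation with integrable boundary conditions II - Baker–Akhiezer theory, arXiv preprint, (December 2024)
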